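\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\St{\mathbb{S}}
\def\EE{{\mathcal E}}
\def\CC{{\mathcal C}}
\def\XX{{\mathcal X}}
\def\ind{\mathbf{1}}
\def\med{\mathrm{med}}
\newcommand{\pr}[1]{\left\langle #1\right\rangle}
\newcommand{\fin}{\hspace*{\fill}\rule{2mm}{2mm}\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{The Minority Species in $A+B\to\emptyset$:\\
Exact Decay Constant in dimension $d=1$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Particles of two types perform independent random walks on $\Z$, with arbitrary positive jump rates, and opposite types annihilate on contact. The initial densities are $\rho_A<\rho_B$. We prove that the density of $A$ particles at time $t$ is $\exp(-(\lambda+o(1))\sqrt t)$, and we identify $\lambda$ as the value of a control problem for a two-phase Stefan equation. This closes the gap between the bounds of Bramson and Lebowitz. We compute the asymptotics of $\lambda$ as $\rho_A\to0$ and, for equal rates, as $\rho_A\to\rho_B$. The constant is always strictly smaller than the one predicted by the trapping problem and, unlike the latter, it depends on the jump rate of the minority.
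\end{abstract}

\section{Introduction.}

The reaction $A+B\to\emptyset$ is a basic example of a kinetics ruled by fluctuations. We work with its standard lattice version. At time $0$, the sites of $\Z$ receive independent Poisson numbers of $A$ and $B$ particles, with means $0<\rho_A<\rho_B$. A particle of type $i\in\{A,B\}$ jumps to each of its two neighbours at rate $D_i>0$. Whenever a site holds both types, at time $0$ as well, they are removed in pairs until at most one type is left. We set
\[
\rho=\rho_B-\rho_A,\qquad n_A(t)=E[\text{number of $A$ particles at site $0$ at time $t$}].
\]
The rate equations of chemistry predict that $n_A(t)$ decays exponentially. The true decay is slower, because it is dominated by rare regions which shelter the minority. The problem is to find the exact asymptotics of $\log n_A(t)$.

Here is what is known.
\begin{itemize}
\item For $D_A=D_B$, Bramson \& Lebowitz \cite{BL88,BL91} proved that $-\log n_A(t)$ eventually lies between two constant multiples of $(\rho^2/\rho_B)\sqrt t$. They also found the order of decay in all other dimensions.
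\item In the {\it trapping problem}, a single $A$ moves among independent $B$ particles of density $r$, which are never removed. Its survival probability is
\begin{equation}\label{trap}
\exp\big(-(c_*r+o(1))\sqrt t\big),\qquad c_*=4\sqrt{D_B/\pi},
\end{equation}
whatever $D_A$. This is due to Bray \& Blythe \cite{BB}. For proofs, see Moreau, Oshanin, B\'enichou \& Coppey \cite{MOBC}, and Drewitz, G\"artner, Ram\'\i rez \& Sun \cite{DGRS}.
\item For $D_A\ne D_B$, Cabezas, Rolla \& Sidoravicius \cite{CRS} constructed the annihilating system, and studied its recurrence and its decay at equal densities.
\end{itemize}
To our knowledge, the convergence of $t^{-1/2}\log n_A(t)$ has remained open, even for equal rates. One might hope to use (\ref{trap}) with $r=\rho$, since only the excess of $B$ particles remains at large times. This turns out to be wrong, because two scenarios have costs of the same order.
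\begin{itemize}
\item {\bf A trap.} The $B$ particles are forced to avoid a given trajectory. About $\sqrt t$ of them have to be diverted.
\item {\bf A droplet.} The $A$ particles are initially in the majority on an interval of length of order $\sqrt t$. They need a time of order $t$ to disappear.
\end{itemize}

We now describe all possible mixtures of these scenarios. Rescale time by $t$ and space by $\sqrt t$, and let $\St=[0,1]\times\R$. Primes denote derivatives in space. On this scale the two types do not overlap, so that the state is one signed density $u$, whose positive and negative parts $u^+$ and $u^-$ are the densities of $B$ and $A$. If the particles are given a drift $\beta(s,x)$, then
\begin{equation}\label{stefan}
\partial_su=\Phi(u)''-(\beta u)',\qquad \Phi(z)=D_Bz^+-D_Az^-.
\end{equation}
The price of the initial profile is measured by
\begin{equation}\label{ell}
\ell(z)=\sup_{p\in\R}\{pz-\Lambda(p)\},\qquad \Lambda(p)=\rho_B(e^p-1)+\rho_A(e^{-p}-1).
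\end{equation}
Equivalently, $\ell$ and its derivative vanish at $\rho$, and its second derivative is $(z^2+4\rho_A\rho_B)^{-1/2}$.

A {\it control} consists of a function $u_0$ with $\int\ell(u_0)\,dx<\infty$, and of a bounded Borel function $\beta$ with compact support in $\St$. It determines a unique solution $u$ of (\ref{stefan}), see Lemma~\ref{pde}. We call it {\it successful} if $u_1$ is not nonnegative, that is, if $\pr{u_1,\chi}<0$ for some nonnegative $\chi\in C_c^\infty(\R)$. Define
\begin{equation}\label{cost}
I(u_0,\beta)=\int_\R\ell(u_0)\,dx+\iint_\St\frac{\beta^2}{4}\Big(\frac{u^+}{D_B}+\frac{u^-}{D_A}\Big)ds\,dx,
\end{equation}
and
\begin{equation}\label{lambda}
\lambda=\inf\{I(u_0,\beta):\ (u_0,\beta)\text{ is a successful control}\}.
\end{equation}

\begin{theo}\label{main}
For all $0<\rho_A<\rho_B$ and all $D_A,D_B>0$,
\[
\lim_{t\to\infty}\frac{1}{\sqrt t}\log n_A(t)=-\lambda .
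\]
\end{theo}

We do not have a closed form for $\lambda$ at general densities. The formula does give the following information.

\begin{prop}\label{const} Estimates for the constant.
\begin{enumerate}
\item For all values of the parameters,
\[
\frac{\sqrt{D_B}}{8}\,\frac{\rho^2}{\rho_B}\le\lambda<c_*\rho .
\]
\item If $\rho_A\to0$, the other parameters being fixed, then $\lambda\to c_*\rho_B$.
\item If $D_A=D_B$, and $\rho_A\to\rho_B$ with $\rho_B$ fixed, then
\[
\lambda\sim\sqrt{\frac{\pi D_B}{2}}\;\frac{\rho^2}{\rho_B}.
\]
\item If $D_B-D_A$ is positive and small enough, then $\limsup\lambda\rho_B/\rho^2<\sqrt{\pi D_B/2}$ as $\rho_A\to\rho_B$. In particular, $\lambda$ depends on $D_A$.
\end{enumerate}
\end{prop}

\begin{rem}
For $\beta=0$, equation (\ref{stefan}) is the classical segregation limit of competing species \cite{DHMP}. It was derived from a related particle system in \cite{DFPV}. Our use of exponential martingales and weakly biased dynamics follows Kipnis, Olla \& Varadhan \cite{KOV}, and the dual description of drifts is as in Dawson \& G\"artner \cite{DG}. In the physics literature, Meerson, Vilenkin \& Krapivsky \cite{MVK} treat the survival of a fixed target as a hydrodynamic large deviation.
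\end{rem}

The lower bound on $n_A(t)$ is obtained by implementing a control. The upper bound meets two obstacles. First, the survival of one particle cannot be read off $u$, whereas (\ref{lambda}) asks that a positive mass survive. We therefore keep whole trajectories in the limit. The survivor leaves a compact set that the $B$ trajectories cannot touch before they die, and we open around this set a corridor for a small mass of $A$, at an arbitrarily small price. Secondly, the mobility vanishes with $u$, and the cost is not convex in the density and the current, so that the usual mollification of a limiting profile is not available. Instead, we truncate the drift along trajectories. This creates a small source term, which we remove by a comparison principle.

Section~\ref{tech} contains the analytic lemmas and the truncation. The limits of the particle system are described in Section~\ref{limits}. The upper and lower bounds in Theorem~\ref{main} are proved in Sections~\ref{upper} and~\ref{lower}, and Proposition~\ref{const} in Section~\ref{estim}.

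\section{Technical Lemmas.}\label{tech}

Since $\ell(z)\ge c\min(|z-\rho|,|z-\rho|^2)$ for some $c>0$,
\begin{equation}\label{init}
\int\ell(u_0)<\infty\quad\Longrightarrow\quad u_0-\rho\in L^1+L^2\subset H^{-1},\qquad u_0^-\in L^1 .
\end{equation}
The total variation of a measure $f$ is written $\|f\|$.

\subsection{The macroscopic equation}

A {\it flux} is a Borel function $J(s,x,z)$, uniformly Lipschitz in $z$, which vanishes for $z=0$ and for $|x|$ large. Let $f$ be a finite signed measure on $(0,1]\times\R$. A {\it solution} of
\begin{equation}\label{gen}
\partial_su=\Phi(u)''-J(u)'+f
\end{equation}
is a family of distributions $(u_s)_{0\le s\le 1}$, given for almost every $s$ by a function with $u-\rho\in L^2(\St)$, such that for all $t\le1$ and $\varphi\in C_c^\infty(\St)$,
\[
\pr{u_t,\varphi_t}-\pr{u_0,\varphi_0}=\int_0^t\!\!\int\big(u\,\partial_s\varphi+\Phi(u)\varphi''+J(u)\varphi'\big)+\int_{(0,t]\times\R}\varphi\,df .
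\]

\begin{lemma}\label{pde}
(i) If $f=0$ and $u_0-\rho\in H^{-1}$, then (\ref{gen}) has a unique solution. If $\tilde u$ solves the same equation with an additional term $F\in L^2(0,1;H^{-2})$, then
\begin{equation}\label{stab}
\sup_s\|u_s-\tilde u_s\|_{H^{-1}}+\|u-\tilde u\|_{L^2(\St)}\le C\big(\|u_0-\tilde u_0\|_{H^{-1}}+\|F\|_{L^2(0,1;H^{-2})}\big).
\end{equation}
The constant depends only on $D_A,D_B$ and on the Lipschitz constant of $J$.

(ii) Let $u$ solve (\ref{gen}), and let $w$ solve it with $f=0$ and $w_0=u_0$. Then $\pr{w_1-u_1,\chi}\le\|f^-\|$ for all $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$.
\end{lemma}

\noindent{\bf Proof:} If two functions differ by $y$, their images by $\Phi$ and $J$ differ by $Dy$ and $cy$, where $D$ is a measurable function with values between $D_A$ and $D_B$, and $c$ is bounded.

(i) Let $G=(1-\partial_x^2)^{-1}$. With the scalar product $\pr{z,G\tilde z}$ on $H^{-1}$, the spaces $L^2\subset H^{-1}\subset H^{-2}$ form a Gelfand triple. The operator ${\mathcal A}_sz=-\Phi(\rho+z)''+J(\rho+z)'$ is Lipschitz from $L^2$ to $H^{-2}$, and ${\mathcal A}_s0$ is bounded, uniformly in $s$. For $y=z-\tilde z$,
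\begin{align*}
\pr{{\mathcal A}_sz-{\mathcal A}_s\tilde z,Gy}&=\pr{Dy,y-Gy}-\pr{cy,(Gy)'}\\
&\ge\tfrac12\min(D_A,D_B)\|y\|_2^2-C\|y\|_{H^{-1}}^2 .
\end{align*}
Under these conditions, the theorem of Lions on monotone operators \cite[Ch.~2]{Li} gives a unique solution of $\partial_sz+{\mathcal A}_sz=0$ in $L^2(0,1;L^2)\cap C([0,1];H^{-1})$, for each initial datum in $H^{-1}$. When $f=0$, any solution in our sense has its time derivative in $L^2(0,1;H^{-2})$, and so belongs to this class. The same inequality and Gronwall's lemma give (\ref{stab}).

(ii) We use the classical duality method. The difference $y=w-u$ is in $L^2(\St)$, and solves $\partial_sy=(Dy)''-(cy)'-f$ with $y_0=0$. Take smooth $D_n\to D$ and $c_n\to c$ almost everywhere, obeying the same bounds, and constant for $|x|$ large. Let $\varphi_n$ solve
\[
\partial_s\varphi_n+D_n\varphi_n''+c_n\varphi_n'=0,\qquad\varphi_n(1,\cdot)=\chi .
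\]
Then $0\le\varphi_n\le1$, and $\varphi_n$ decays rapidly with its derivatives, so that it can be used as a test function. Multiplying its equation by $\varphi_n''$ shows that $\varphi_n'$ and $\varphi_n''$ are bounded in $L^2(\St)$, uniformly in $n$. Now
\[
\pr{y_1,\chi}=\iint y\big((D-D_n)\varphi_n''+(c-c_n)\varphi_n'\big)-\int\varphi_n\,df .
\]
The first term tends to $0$, since $y(D-D_n)$ and $y(c-c_n)$ tend to $0$ in $L^2(\St)$. The second is at most $\|f^-\|$.\fin

A control is {\it smooth} if $u_0-\rho$ and $\beta$ are $C^\infty$ with compact support.

\begin{lemma}\label{smooth}
The infimum in (\ref{lambda}) may be restricted to smooth controls.
\end{lemma}

\noindent{\bf Proof:} Take a successful control. Cutting off and mollifying $u_0-\rho$ gives functions $u_0^n$ with $u_0^n-u_0\to0$ in $H^{-1}$, and $\int\ell(u_0^n)\le\int\ell(u_0)$ by convexity. Take smooth $\beta_n\to\beta$ almost everywhere, with a common bound and a common compact support. Then $(\beta_n-\beta)u\to0$ in $L^2(\St)$. By (\ref{stab}), $u^n-u\to0$ in $L^2(\St)$ and $u^n_1-u_1\to0$ in $H^{-1}$. Hence $(u_0^n,\beta_n)$ is eventually successful, and $\limsup I(u_0^n,\beta_n)\le I(u_0,\beta)$.\fin

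\subsection{Clouds of killed trajectories}

A {\it cloud} of type $i$ is a measure $\nu$ on a filtered space, together with a continuous adapted process $(X_s)_{s\le1}$, a stopping time $\zeta\in(0,1]\cup\{\infty\}$, and a predictable drift $v$. We require that $\nu$ be finite on each set $\{|X_0|\le R\}$, and that on this set
\[
M_s=X_{s\wedge\zeta}-X_0-\int_0^{s\wedge\zeta}v_r\,dr
\]
be a martingale with bracket $2D_i(s\wedge\zeta)$. We also require that the {\it energy}
\[
\EE_i=\frac1{4D_i}\int\!\!\int_0^{\zeta\wedge1}v_s^2\,ds\,d\nu
\]
be finite. The {\it profile} and the {\it death measure} of the cloud are
\[
m_s=\nu(X_s\in\cdot\,,\ \zeta>s),\qquad\kappa=\nu\big((\zeta,X_\zeta)\in\cdot\,,\ \zeta\le1\big).
\]
A {\it pair} consists of one cloud of each type, with profiles $a_s,b_s$ and death measures $\kappa_A,\kappa_B$, such that
\begin{itemize}
\item[(H1)] $a_0\in L^1$, $b_0-\rho\in L^1+L^2$, $\|\kappa_B\|<\infty$, and $\sup_s\pr{b_s,e^{-|x|}}<\infty$;
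\item[(H2)] $a_s$ and $b_s$ are mutually singular for almost every $s$.
\end{itemize}
Its {\it cost} is $\CC=\int\ell(b_0-a_0)\,dx+\EE_A+\EE_B$.

\begin{lemma}\label{reg}
Consider a pair, and a bounded Borel function $\beta$ with compact support. Assume that for both types, all $t\le1$ and all $\varphi\in C_c^\infty(\St)$,
\begin{equation}\label{FP}
\pr{m_t,\varphi_t}+\int_{(0,t]\times\R}\varphi\,d\kappa=\pr{m_0,\varphi_0}+\int_0^t\pr{m_s,\partial_s\varphi+D_i\varphi''+\beta\varphi'}ds .
\end{equation}
Then $u=b-a$ solves (\ref{gen}) with $J=\beta z$ and $f=\kappa_A-\kappa_B$. Moreover $b_s=u_s^+$ and $a_s=u_s^-$ for almost every $s$.
\end{lemma}

\noindent{\bf Proof:} Let $g_s$ be the heat kernel of $D_i\partial_x^2$. By (H1), test functions with Gaussian decay are allowed in (\ref{FP}). Hence, for almost every $t$,
\[
m_t=g_t*m_0-\int_0^tg'_{t-s}*(\beta m_s)\,ds-\int_{(0,t)\times\R}g_{t-s}(\cdot-y)\,\kappa(ds,dy).
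\]
The measures $\beta m_s$ have bounded total variation, $\kappa$ is finite, $\|g_s\|_2=Cs^{-1/4}$ and $\|g_s'\|_2=Cs^{-3/4}$. Minkowski's inequality shows that $a$ and $b-\rho$ belong to $L^2(\St)$. By (H2) they satisfy $b=u^+$ and $a=u^-$, so that $D_Bb-D_Aa=\Phi(u)$. It remains to subtract the two equations (\ref{FP}).\fin

The next lemma turns a pair into a control.

\begin{lemma}\label{trunc}
Consider a pair with $\kappa_B\le\kappa_A$. If $\pr{b_1-a_1,\chi}<0$ for some nonnegative $\chi\in C_c^\infty(\R)$, then $\CC\ge\lambda$.
\end{lemma}

\noindent{\bf Proof:} We may assume $\CC<\infty$ and $\chi\le1$. Fix $\epsilon\in(0,1)$.

\noindent\underline{Truncation of the drift}. In each cloud, set $v^K=v\,\ind\{|v|\le K,\ |X|\le K\}$. Let $L$ be the stochastic exponential of $\int(v^K-v)\,dM/(2D_i)$, and let $\sigma$ be the first time at which $|L-1|=\epsilon$, with $\sigma=\infty$ if there is none. By It\^o's isometry,
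\[
\epsilon^2\nu(\sigma\le1)\le\frac{(1+\epsilon)^2}{2D_i}\int\!\!\int_0^{\zeta\wedge1}(v_s-v_s^K)^2ds\,d\nu .
\]
Choose $K$ so that $\nu(\sigma\le1)\le\epsilon$ for both types. Replace $\nu$ by $L_{\sigma\wedge1}\nu$, and $\zeta$ by $\zeta\wedge\sigma$. By Girsanov's theorem, this is a cloud with drift $v^K$ and with the same initial profile. We mark its attributes with a tilde. Since $|L_{\sigma\wedge1}-1|\le\epsilon$, we have $\tilde m_s\le(1+\epsilon)m_s$ and $\tilde\EE_i\le(1+\epsilon)\EE_i$, and
\begin{equation}\label{err}
\|\tilde\kappa-\kappa\|\le\epsilon(\|\kappa\|+3),\qquad|\pr{\tilde m_1-m_1,\chi}|\le\epsilon(\pr{m_1,\chi}+1).
\end{equation}
In particular, the new clouds form a pair.

Let $\beta_i(s,x)$ be the conditional mean of $v^K_s$, in the new cloud of type $i$, given that the trajectory is alive at $(s,x)$. It is defined $ds\,\tilde m_s(dx)$-almost everywhere. By (H2), one function $\beta$ serves for both types, with $|\beta|\le K\ind\{|x|\le K\}$. It\^o's formula gives (\ref{FP}). By Lemma~\ref{reg}, $u=\tilde b-\tilde a$ solves (\ref{gen}) with $J=\beta z$ and $f=\tilde\kappa_A-\tilde\kappa_B$. Jensen's inequality gives
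\begin{equation}\label{jensen}
\iint\frac{\beta^2}4\Big(\frac{u^+}{D_B}+\frac{u^-}{D_A}\Big)\le(1+\epsilon)(\EE_A+\EE_B).
\end{equation}

\noindent\underline{Removal of the source}. Let $\med$ denote the median of three numbers, and define a new flux by
\[
J(s,x,z)=\beta(s,x)\,\med\big(0,u(s,x),z\big).
\]
Since $J(u)=\beta u$, the function $u$ also solves (\ref{gen}) with this flux. Let $w$ be the solution with this flux, the same initial datum, and no source. By Lemma~\ref{pde}(ii), by (\ref{err}), and because $\kappa_B\le\kappa_A$,
\[
\pr{w_1,\chi}\le\pr{u_1,\chi}+\|f^-\|\le\pr{b_1-a_1,\chi}+C\epsilon,
\]
where $C$ does not depend on $\epsilon$. This is negative for small $\epsilon$.

Write $J(w)=\hat\beta w$, with $\hat\beta=0$ where $w=0$. Then $|\hat\beta|\le|\beta|$, and $(u_0,\hat\beta)$ is a successful control, with solution $w$. The drift $\hat\beta$ vanishes unless $u$ and $w$ have the same sign, and $\hat\beta^2|w|\le\beta^2|u|$. Thus (\ref{jensen}) gives $\lambda\le I(u_0,\hat\beta)\le(1+\epsilon)\CC$.\fin

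Our clouds will arise as measures on path space. Let $\XX$ be the product of the Skorokhod space $D([0,1],\R)$ and of $[0,1]\cup\{\infty\}$, where the point $\infty$ is isolated. Its elements are written $(\omega,\zeta)$. Let $\mu_i$ be the law of the Brownian motion with generator $D_i\partial_x^2$, started from Lebesgue measure. We use the continuous weight
\[
W(\omega)=\big(1+\sup_s|\omega_s|\big)\exp\big(-\inf_s|\omega_s|\big).
\]
A process $\theta$ is {\it simple} if there are times $0=s_0<\dots<s_k=1$ such that, on each $(s_j,s_{j+1}]$, it equals a continuous compactly supported function of $(\omega_{s_0},\dots,\omega_{s_j})$. We then set
\[
Y_i^\theta(\omega,\zeta)=\int_0^{\zeta\wedge1}\theta_s\,d\omega_s-D_i\int_0^{\zeta\wedge1}\theta_s^2\,ds .
\]
The first integral is a finite sum, and $|Y_i^\theta|\le C_\theta W$.

\begin{lemma}\label{riesz}
Let $\nu$ be a measure on $\XX\cap\{\zeta>0\}$, with $\pr{\nu,W}<\infty$, whose path marginal is absolutely continuous with respect to $\mu_i$. If $\sup_\theta\pr{\nu,Y_i^\theta}$ is finite, then $\nu$ is a cloud with $X=\omega$, and its energy is this supremum.
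\end{lemma}

\noindent{\bf Proof:} Put $\|\theta\|_\nu^2=\int\!\int_0^{\zeta\wedge1}\theta^2ds\,d\nu$. By homogeneity, the form $\theta\mapsto\int\!\int_0^{\zeta\wedge1}\theta\,d\omega\,d\nu$ is continuous for this norm. It is therefore represented by a predictable $v$ in the closure of the simple processes, and the supremum equals $\|v\|_\nu^2/(4D_i)$. On $\{|\omega_0|\le R\}$, the increment $M_t-M_s$ is then orthogonal to all bounded functions of the path up to time $s$. It also vanishes on $\{\zeta\le s\}$. Hence $M$ is a martingale for the filtration generated by the stopped path and the events $\{\zeta\le s\}$. Its bracket is $2D_i(s\wedge\zeta)$, by absolute continuity.\fin

A cloud obtained from Lemma~\ref{riesz} is called {\it canonical}.

\section{Limits of the particle system.}\label{limits}

We use the construction of \cite{CRS}. Each particle has an independent free trajectory, defined for all times, and an independent label which breaks ties. It follows this trajectory until it dies. Let $P$ be the law of the system. We only need three facts: death times are stopping times of the joint filtration; particles die in pairs of opposite types, at the same time and place; and two living particles of opposite types never share a site. Since jumps are to nearest neighbours, two such particles keep their order.

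Set $N=\sqrt t$. A particle with free trajectory $S$ is recorded as $(\omega,\zeta)\in\XX$. Here $\omega_s=S(N^2s)/N$, and $\zeta$ is its death time divided by $N^2$, or $\infty$ if it is alive at time $t$. Define
\[
\nu_i^N=\frac1N\sum_{\text{particles of type }i}\delta_{(\omega,\zeta)} .
\]
Under $P$, the rescaled free paths of type $i$ form a Poisson process. Write its intensity as $N\rho_i\mu_i^N$. If $O=\sup_s|\omega_s-\omega_0|$, then $W\le1+2O$ and $W\le(1+|\omega_0|+O)e^{O-|\omega_0|}$. All exponential moments of $O$ are bounded uniformly in $N\ge1$. Thus Donsker's theorem gives, for every $k\ge1$,
\begin{equation}\label{donsker}
(e^{kW}-1)\mu_i^N\longrightarrow(e^{kW}-1)\mu_i\quad\text{weakly, as finite measures.}
\end{equation}
We say that $\nu^N\to\nu$ when $W\nu^N\to W\nu$ weakly. This implies $\pr{\nu^N,F}\to\pr{\nu,F}$ whenever $|F|\le CW$ and $F$ is continuous at $\nu$-almost every point. Finally, we recall the entropy inequality
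\begin{equation}\label{entropy}
E_Q[G]\le H(Q|P)+\log E_P[e^G].
\end{equation}

\begin{prop}\label{limit}
Let $Q_N$ be laws with $H(Q_N|P)/N\to h<\infty$ along a sequence $N\to\infty$. Under $Q_N$, the sequence $(\nu_A^N,\nu_B^N)$ is tight. Let $(\nu_A,\nu_B)$ be a limit in law. Almost surely, its restriction to $\{\zeta>0\}$ is a pair of canonical clouds, with $\kappa_A=\kappa_B$, with $a_0$ and $b_0$ mutually singular, and
\begin{equation}\label{u0}
\pr{b_0-a_0,p}=\pr{\nu_B,p(\omega_0)}-\pr{\nu_A,p(\omega_0)}\qquad\text{for }p\in C_c(\R).
\end{equation}
Its cost satisfies $E[\CC]\le h$.
\end{prop}

\noindent{\bf Proof:}
\underline{Tightness}. For a Borel set $V$ of paths, (\ref{entropy}) gives
\[
E_{Q_N}\pr{\nu_i^N,W\ind_V}\le\frac1k\Big(\frac{H(Q_N|P)}N+\rho_i\pr{\mu_i^N,(e^{kW}-1)\ind_V}\Big).
\]
By (\ref{donsker}), the means of the measures $W\nu_i^N$ are bounded and tight. This implies tightness in law. Using Skorokhod's representation, we assume from now on that the convergence is almost sure.

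We shall use the following observation twice. Suppose that $E_P[\exp(NG_j^N)]\le1$ for $j=1,2,\dots$, and that $G_j^N\to G_j$ in our representation. By (\ref{entropy}), the $Q_N$-mean of $\max(0,G_1^N,\dots,G_k^N)$ is at most $(H(Q_N|P)+\log(k+1))/N$. Fatou's lemma and monotone convergence then give
\begin{equation}\label{sup}
E\big[0\vee\sup_jG_j\big]\le h .
\end{equation}

\noindent\underline{Absolute continuity}. Apply (\ref{sup}) to $\pr{\nu_i^N,F}-\rho_i\pr{\mu_i^N,e^F-1}$, for continuous path functionals with $0\le F\le C(1\wedge W)$. We take a countable family of such $F$, rich enough that $k(1\wedge W)\ind_V$ is an increasing limit of them for every integer $k$ and every open $V$. There is thus an almost surely finite $Z$ such that, for all $k$ and all open $V$,
\[
k\pr{\nu_i,(1\wedge W)\ind_V}\le Z+\rho_ie^k\pr{\mu_i,(1\wedge W)\ind_V}.
\]
By outer regularity, the path marginal of $\nu_i$ is absolutely continuous with respect to $\mu_i$. In particular, it is carried by continuous paths.

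\noindent\underline{Deaths}. For $\varphi\in C_c(\St)$, the functional $\varphi(\zeta,\omega_\zeta)\ind\{\zeta\le1\}$ has the same integral under $\nu_A^N$ and $\nu_B^N$, and hence under $\nu_A$ and $\nu_B$. On $\{\zeta>0\}$, this says that $\kappa_A=\kappa_B$. On $\{\zeta=0\}$, it gives (\ref{u0}).

\noindent\underline{Cost}. Let $p\in C_c(\R)$, and let $\theta_A,\theta_B$ be simple. Define $Y_i^{\theta,N}$ as $Y_i^\theta$, with $\theta_s^2$ replaced by $2N^2(\cosh(\theta_s/N)-1)$. The product of the $\exp(Y_i^{\theta_i,N})$ over all particles has finitely many nontrivial factors. Because death times are stopping times, it is the terminal value of a martingale started from $1$. Consequently
\[
G^N=\pr{\nu_B^N-\nu_A^N,p(\omega_0)}-\frac1N\sum_{x\in\Z}\Lambda\big(p(x/N)\big)+\sum_i\pr{\nu_i^N,Y_i^{\theta_i,N}}
\]
satisfies $E_P[\exp(NG^N)]=1$. Apply (\ref{sup}) to a countable dense family of $(p,\theta_A,\theta_B)$. With $u_0=b_0-a_0$, we obtain from (\ref{ell})
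\begin{equation}\label{bound}
E\Big[\int\ell(u_0)\,dx+\sum_i\sup_\theta\pr{\nu_i,Y_i^\theta}\Big]\le h .
\end{equation}
By Lemma~\ref{riesz}, we have two canonical clouds, and (\ref{bound}) is the bound on the cost.

\noindent\underline{Segregation}. Fix $0\le s<r\le1$, and let $\pi_i$ be the image by $(\omega_s,\omega_r)$ of the restriction of $\nu_i$ to $\{\zeta>r\}$. It is absolutely continuous on $\R^2$. Every point in the support of $\nu_i$ is a limit of atoms of $\nu_i^N$, and living particles of opposite types keep their order. Therefore
\[
(x-\tilde x)(y-\tilde y)\ge0\qquad\text{for }(x,y)\in\mathrm{supp}\,\pi_A,\ (\tilde x,\tilde y)\in\mathrm{supp}\,\pi_B .
\]
Suppose that the first marginals of $\pi_A$ and $\pi_B$ are not mutually singular. Then there are uncountably many $x$ above which both supports have a section of positive length. For such $x$, let $I_x$ be the interior of the convex hull of the section of $\mathrm{supp}\,\pi_A$. If $x_1<x_2<x_3$ are three such points, any point of the section of $\mathrm{supp}\,\pi_B$ above $x_2$ separates $I_{x_1}$ from $I_{x_3}$. So each rational lies in at most two of the nonempty open intervals $I_x$, which is a contradiction. Letting $r\downarrow s$, we see that $a_s$ and $b_s$ are mutually singular for every $s<1$.

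In particular $a_0=u_0^-$ and $b_0=u_0^+$. Condition (H1) now follows from (\ref{init}), from $\|\kappa_B\|=\|\kappa_A\|\le\int a_0$, and from $\pr{\nu_B,W}<\infty$.\fin

\section{Upper bound for the minority density.}\label{upper}

\subsection{From one survivor to a positive mass}

A compact set $\Gamma\subset\St$ containing $(0,0)$ is a {\it shield} for a pair if
\begin{itemize}
\item[(S1)] for every $(s,x)\in\Gamma$, every neighbourhood of $\Gamma$ contains the graph of a continuous function on $[s,1]$ starting from $x$;
\item[(S2)] for $\nu_B$-almost every trajectory, $(s,X_s)\notin\Gamma$ at all times $s\in[0,1]$ with $s<\zeta$.
\end{itemize}
Note that $B$ trajectories are allowed to die on $\Gamma$.

\begin{prop}\label{shield}
Consider a pair of canonical clouds with $\kappa_A=\kappa_B$, and with $a_0,b_0$ mutually singular. If it has a shield, then $\CC\ge\lambda$.
\end{prop}

\noindent{\bf Proof:} Assume $\CC<\infty$. Write $\kappa$ for the common death measure, and $u_0=b_0-a_0$. Fix $\eta>0$, and set
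\[
s_0=\inf\big\{r\ge0:\ \kappa(\Gamma\cap\{s>r\})\le\eta\big\}.
\]
Then $\kappa(\Gamma\cap\{s>s_0\})\le\eta$. If $s_0>0$, we also have $\kappa(\Gamma\cap\{s\ge s_0\})\ge\eta$.

\noindent\underline{Clearing a corridor}. Let $V_\delta$ be the set of $(\omega,\zeta)$ such that $\zeta>s_0$, and such that $(s,\omega_s)$ is within distance $\delta$ of $\Gamma$ for some $s\in[s_0,\zeta\wedge1]$. It has finite $\nu_B$-measure. A continuous trajectory belonging to every $V_\delta$ touches $\Gamma$, and by (S2) it almost always does so at time $\zeta$. We can thus fix $\delta>0$ with $\nu_B(V_\delta)\le2\eta$. Let $U$ be the open $\delta$-neighbourhood of $\Gamma$ in $\St$, and let $\hat\nu_B$ be the restriction of $\nu_B$ to $V_\delta^c$. From time $s_0$ on, no living trajectory of $\hat\nu_B$ is in $U$.

Removing $V_\delta$ changes the drift of the other trajectories, and we have to bound the new energy. Let $M$ and $v$ be the martingale and the drift of $\nu_B$. For a simple $\theta$, put
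\[
Z=\int_0^1\theta\,dM-D_B\int_0^{\zeta\wedge1}\theta^2ds .
\]
Since $\int(e^Z-1)\,d\nu_B=0$,
\[
\int Z\,d\hat\nu_B\le\int_{V_\delta^c}(e^Z-1)\,d\nu_B=\int_{V_\delta}(1-e^Z)\,d\nu_B\le2\eta .
\]
Optimizing over the multiples of $\theta$ gives $\int\!\int\theta\,dM\,d\hat\nu_B\le2\sqrt{2\eta D_B}\,\|\theta\|_{\hat\nu_B}$. By the Cauchy--Schwarz inequality, the drift $v$ contributes at most $2\sqrt{D_B\EE_B}\,\|\theta\|_{\hat\nu_B}$ to $\int\!\int\theta\,d\omega\,d\hat\nu_B$. By Lemma~\ref{riesz}, $\hat\nu_B$ is therefore a cloud, of energy at most $(\sqrt{\EE_B}+\sqrt{2\eta})^2$.

Its initial profile is $b_0-k$, where $0\le k\le u_0^+$ and $\int k\le2\eta$. The slope of $\ell$ is bounded below on $[0,\infty)$, so that $\int\ell(u_0-k)\le\int\ell(u_0)+C\eta$.

\noindent\underline{Filling the corridor}. We define an auxiliary cloud $\alpha$ of type $A$.
\begin{itemize}
\item If $s_0=0$, it consists of Brownian trajectories started from Lebesgue measure on $(-\delta,\delta)$, and killed when they leave $U$.
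\item If $s_0>0$, it is a copy of $\nu_A$, with one change. A trajectory due to die on $\Gamma\cap\{s\ge s_0\}$ goes on as an independent Brownian motion, and is killed when it leaves $U$.
\end{itemize}
In both cases, $\alpha$ has finite mass and energy at most $\EE_A$. By (S1) and the support theorem for Brownian motion, a positive mass of its trajectories is alive and in $U$ at time $1$.

Let $\hat\nu_A$ be the disjoint union of $\nu_A$ and $\epsilon\alpha$. The new parts of trajectories lie in $U\cap\{s\ge s_0\}$, so that (H2) holds for $(\hat\nu_A,\hat\nu_B)$. Condition (H1) is clear, and
\[
\hat\kappa_B\le\kappa\le\hat\kappa_A .
\]
At time $1$, the open set $\{x:(1,x)\in U\}$ carries some $A$ mass and no $B$ mass. Lemma~\ref{trunc} applies. With $\alpha_0$ the initial profile of $\alpha$, it gives
\[
\lambda\le\int\ell(u_0-k-\epsilon\alpha_0)\,dx+(1+\epsilon)\EE_A+\big(\sqrt{\EE_B}+\sqrt{2\eta}\big)^2 .
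\]
Here $\alpha_0$ is $\ind_{(-\delta,\delta)}$ or $u_0^-$. The integral is finite for $\epsilon=1$, because $\ell(z-1)\le C(1+\ell(z))$ for all $z$, and $\ell(2z)\le C\ell(z)$ for $z\le0$. By convexity, its upper limit as $\epsilon\to0$ is at most $\int\ell(u_0-k)$. We conclude by letting $\epsilon\to0$, and then $\eta\to0$.\fin

\subsection{Proof of the upper bound}

By translation invariance, $n_A(t)$ is the mean number of $A$ particles which start at $0$ and are alive at time $t$. Let $S_N$ be the event that there is at least one. If $\xi$ is Poisson with mean $\rho_A$, then
\[
n_A(N^2)\le NP(S_N)+E[\xi\,\ind\{\xi>N\}],
\]
and the last term decays faster than any exponential in $N$. So it suffices to prove that $h\ge\lambda$ whenever $-N^{-1}\log P(S_N)\to h<\infty$ along a sequence.

Take $Q_N=P(\,\cdot\,|S_N)$, for which $H(Q_N|P)=-\log P(S_N)$. Let $\gamma_N$ be the rescaled path of the survivor from $0$ with the lowest label, and let $\Gamma_N$ be the closure of its graph. The nonempty compact subsets of $[0,1]\times[-\infty,\infty]$ form a compact space for the Hausdorff distance. By Proposition~\ref{limit} and Skorokhod's representation, we may assume that
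\[
(\nu_A^N,\nu_B^N,\Gamma_N)\longrightarrow(\nu_A,\nu_B,\Gamma)\quad\text{almost surely},\qquad E[\CC]\le h .
\]
In view of Proposition~\ref{shield}, it remains to see that $\Gamma$ is almost surely a shield. We fix a realization. Clearly $(0,0)\in\Gamma$.

Let $(\omega,\zeta)$ be a point in the support of $\nu_B$, with $\omega$ continuous, and let $r\in[0,1]$ with $r<\zeta$. This point is a limit of $B$ particles which stay on one side of $\gamma_N$ on a fixed neighbourhood of $[0,r]$ in $[0,1]$. Hence
\begin{equation}\label{side}
\omega_s-x\ \text{ is everywhere $\ge0$, or everywhere $\le0$, for }(s,x)\in\Gamma,\ s\le r .
\end{equation}
The profile $b_0$ has infinite mass on both half-lines, while $\kappa_B$ is finite. There are thus such points with $\zeta=\infty$ and with $\omega_0$ of either sign. By (\ref{side}), they enclose $\Gamma$, which is therefore a compact subset of $\St$.

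For a fixed $r$, consider the minimum and the maximum of $\omega_s-x$ over $\Gamma\cap\{s\le r\}$. Adding a constant to $\omega$ adds the same constant to both. Since $\mu_B$ starts from Lebesgue measure, both are nonzero for $\mu_B$-almost every $\omega$. By absolute continuity, this holds $\nu_B$-almost everywhere, simultaneously for all rational $r\in[0,1]$. Together with (\ref{side}), this proves (S2).

For (S1), let $(s,x)\in\Gamma$ with $s<1$; the case $s=1$ is trivial. Let $\bar\gamma_N$ be continuous and within $1/N$ of $\gamma_N$, and choose $s_N\to s$ with $\bar\gamma_N(s_N)\to x$. The function
\[
r\in[s,1]\longmapsto x-\bar\gamma_N(s_N)+\bar\gamma_N\Big(s_N+\frac{(r-s)(1-s_N)}{1-s}\Big)
\]
starts from $x$, and its graph is within distance $o(1)$ of $\Gamma$. This proves (S1), and thus $\limsup t^{-1/2}\log n_A(t)\le-\lambda$.\fin

\section{Lower bound for the minority density.}\label{lower}

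By Lemma~\ref{smooth}, we can start from a smooth successful control $(u_0,\beta)$. Let $u$ be its solution, and take a nonnegative $\chi\in C_c^\infty(\R)$ with $\pr{u_1,\chi}<0$. Let $p(x)$ be the maximizer in (\ref{ell}) for $z=u_0(x)$. Then $p\in C_c^\infty(\R)$, and $\rho_Be^p-\rho_Ae^{-p}=u_0$.

We define $Q_N$, in rescaled units and for large $N$, as follows.
\begin{itemize}
\item The initial numbers at $x\in N^{-1}\Z$ are Poisson, with means $\rho_Be^{p(x)}$ and $\rho_Ae^{-p(x)}$.
\item While it is alive, a particle of type $i$ with $|\omega_0|\le N$ jumps from $x$ to $x\pm1/N$ at rate $N^2D_i\pm N\beta(s,x)/2$. All other rates are unchanged.
\end{itemize}
Almost surely, finitely many particles are affected. Write $m^N_{i,s}$ for the profile of $\nu_i^N$. The formulas for the relative entropy of Poisson variables and of jump processes give
\begin{equation}\label{HQ}
\frac{H(Q_N|P)}N=\int\ell(u_0)\,dx+o(1)+(1+o(1))\sum_iE_{Q_N}\int_0^1\Big\langle m^N_{i,s},\frac{\beta^2}{4D_i}\Big\rangle ds .
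\end{equation}

Under $Q_N$, each path can be realized as an independent symmetric walk, with rate $N^2D_i-N\|\beta\|_\infty/2$ in each direction, plus extra jumps at the times of an independent Poisson process of rate $N\|\beta\|_\infty$. Only the directions of the extra jumps depend on the configuration. Hence the number $Z_N$ of paths which visit a given compact set is dominated by a Poisson variable of mean $O(N)$. It follows that $H(Q_N|P)=O(N)$, and that the variables in (\ref{HQ}) are uniformly integrable.

Consider a limit given by Proposition~\ref{limit} along a subsequence. By (\ref{u0}) and the law of large numbers, $b_0-a_0=u_0$. For $\varphi\in C_c^\infty(\St)$ and $r\le1$, let
\[
\Psi(\omega,\zeta)=\varphi(r\wedge\zeta,\omega_{r\wedge\zeta})-\varphi(0,\omega_0)-\int_0^{r\wedge\zeta}(\partial_s\varphi+D_i\varphi''+\beta\varphi')(s,\omega_s)\,ds .
\]
By Taylor's formula, $\pr{\nu_i^N,\Psi}$ is the sum of three terms. The first is a martingale with bracket $O(Z_N/N^2)$. The second is an error $O(Z_N/N^2)$. The third comes from the free paths which start outside $[-N,N]$, and its mean absolute value tends to $0$. Thus $\pr{\nu_i,\Psi}=0$ almost surely, first for a countable dense set of $(\varphi,r)$, and then for all of them. This is (\ref{FP}).

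Since $\kappa_A=\kappa_B$, Lemma~\ref{reg} and the uniqueness in Lemma~\ref{pde} show that $b_s-a_s=u_s$ for all $s$, and that $b_s=u_s^+$, $a_s=u_s^-$ for almost all $s$. This does not depend on the subsequence. By (\ref{HQ}),
\[
H(Q_N|P)/N\longrightarrow I(u_0,\beta).
\]
Moreover, $\pr{m^N_{B,1}-m^N_{A,1},\chi}$ tends in probability to $\pr{u_1,\chi}<0$. So the event $T_N$, that some $A$ particle is alive in the support of $\chi$ at time $1$, satisfies $Q_N(T_N)\to1$. Taking $G=\ind_{T_N}\log(1/P(T_N))$ in (\ref{entropy}),
\[
\log P(T_N)\ge-\frac{H(Q_N|P)+\log2}{Q_N(T_N)}=-N\big(I(u_0,\beta)+o(1)\big).
\]
Finally $P(T_N)\le CNn_A(N^2)$, by translation invariance. Optimizing over the control, we get $\liminf t^{-1/2}\log n_A(t)\ge-\lambda$. Theorem~\ref{main} is proved.\fin

\section{Estimates for the constant.}\label{estim}

We prove here the four points of Proposition~\ref{const}. From now on, $g_s$ is the heat kernel of $D_B\partial_x^2$. Thus $\|g_1\|_2^2=g_2(0)=(8\pi D_B)^{-1/2}$.

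\subsection{Point 1}

\noindent\underline{Upper bound}. Take $\nu_A=0$, and let $\nu_B$ be the restriction of $\rho\mu_B$ to the paths which avoid $0$, with $\zeta=\infty$. The segment $[0,1]\times\{0\}$ is a shield. Let $q(x)$ be the probability of avoiding $0$ when starting from $x$. Then $b_0=\rho q$, and $\int(1-q)\,dx=c_*$, since this is the mean range of the Brownian motion.

Under the Wiener measure started from $x$, $\exp(Y_B^\theta)$ has mean $1$. By Jensen's inequality, the conditional mean of $Y_B^\theta$, given that $0$ is avoided, is at most $\log(1/q(x))$. Lemma~\ref{riesz} and Proposition~\ref{shield} yield
\[
\lambda\le\int\big(\ell(\rho q)+\rho q\log(1/q)\big)\,dx .
\]
The second derivative of $\ell$ is strictly less than $1/z$ for $z>0$. Hence $\ell(z)<z\log(z/\rho)-z+\rho$ for $0<z<\rho$, and $\lambda<\rho\int(1-q)\,dx=c_*\rho$.

\noindent\underline{Lower bound}. Take a smooth successful control, of cost $I$. Applying (\ref{stab}) to $u$ and to its translate by $y$ gives $\|u(\cdot,\cdot+y)-u\|_{L^2(\St)}\le C|y|$. Thus $u-\rho\in L^2(0,1;H^1)$ and $\partial_su\in L^2(0,1;H^{-1})$, which justifies the chain rule below. First,
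\[
\frac d{ds}\int(u_s^-)^2dx\le C\int(u_s^-)^2dx .
\]
Since the control is successful, $u_s^-\ne0$ for every $s$.

Next, let $S$ be the convex function which vanishes with its derivative at $\rho$, and whose second derivative is $\ind_{(0,2\rho)}$. Its derivative at $u$ is
\[
T=\med(0,u,2\rho)-\rho,\qquad\text{and}\qquad T^2\le2S(u).
\]
The second derivative of $\ell$ is at least $1/(2\rho_B)$ on $[0,2\rho]$, so that $S\le2\rho_B\ell$. Testing (\ref{stefan}) against $T$,
\[
\frac d{ds}\int S(u)=-D_B\int(T')^2+\int T'\beta u\le-\frac{D_B}2\int(T')^2+\frac{\rho}{D_B}\int\beta^2u^+ .
\]
After integration in time,
\begin{equation}\label{energy}
\sup_s\int S(u_s)\,dx\le4\rho_BI,\qquad\int_0^1\|T_s'\|_2^2\,ds\le\frac{8\rho_BI}{D_B}.
\end{equation}
As $u_s^-\ne0$, we have $\rho^4\le\|T_s\|_\infty^4\le\|T_s\|_2^2\,\|T_s'\|_2^2$ for almost every $s$. Integrating, we find $\rho^4\le64\rho_B^2I^2/D_B$, which is the claim.\fin

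\subsection{Point 2}

By Point 1, only a lower bound on $\lambda$ is needed. We use the Pascal principle \cite{MOBC,DGRS}: for independent simple random walks started from each site of $\Z$, the mean number of walks which meet a given piecewise constant trajectory before time $t$ is smallest when the trajectory is constant. For the $B$ walks, this minimum is $(c_*+o(1))N$.

By Mecke's formula, $n_A(t)/\rho_A$ is the survival probability of an extra $A$ particle placed at $0$. Condition on its rescaled free path $\gamma$. Let $V$ be the set of paths which meet $\gamma$ and stay in $[-2R,2R]$. Given $\epsilon\in(0,c_*)$, we can fix $R$ so that $\mu_B^N(V)\ge c_*-\epsilon$ for large $N$, uniformly in $\gamma$. Indeed, if $\gamma$ stays in $[-R,R]$, this follows from the Pascal principle, because the paths which visit $[-R,R]$ and leave $[-2R,2R]$ have small measure. If $\gamma$ leaves $[-R,R]$, it meets all the paths contained in $(0,R)$, or all those contained in $(-R,0)$.

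If the extra particle survives, each $B$ particle with free path in $V$ is annihilated by another $A$ particle, whose free path visits $[-2R,2R]$. The numbers of these $B$ and $A$ paths are independent Poisson variables. Their means are at least $(c_*-\epsilon)\rho_BN$, and at most $C_R\rho_AN$. For small $\rho_A$, Chernoff's bound and Theorem~\ref{main} give
\[
\lambda\ge\big(\sqrt{(c_*-\epsilon)\rho_B}-\sqrt{C_R\rho_A}\big)^2 .
\]
Let $\rho_A\to0$, and then $\epsilon\to0$.\fin

\subsection{Point 3}

Consider the control
\begin{equation}\label{gauss}
u_0=\rho\Big(1-c\,\frac{g_1}{g_2(0)}\Big),\quad\beta=0,\qquad\text{for which}\qquad I\le\frac{c^2\rho^2}{4\sqrt{\rho_A\rho_B}\,g_2(0)} .
\end{equation}
When $D_A=D_B$, its solution satisfies $u_1(0)=\rho(1-c)$, so that it is successful for every $c>1$. Since $1/(4g_2(0))=\sqrt{\pi D_B/2}$, this proves the upper bound.

For the lower bound, take a smooth successful control with $I\le C\rho^2$. The constants below do not depend on $\rho$. Since $S(z)\ge\rho|z-\rho|-\rho^2/2$, the first bound in (\ref{energy}) gives
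\begin{equation}\label{local}
\sup_{s,x}\int_x^{x+1}|u_s|\le C\rho .
\end{equation}
Fix a small $\epsilon>0$. By the second bound, there is a time $r\in[1-\epsilon,1]$ with $u_r-\rho\in H^1$ and $\|T_r'\|_2^2\le C\rho^2/\epsilon$. There is also a point $x_0$ with $u_r(x_0)<0$. It follows that $u_r\le C\epsilon\rho$ on $[x_0-\epsilon^3,x_0+\epsilon^3]$.

Let $\chi$ be a smooth probability density on this interval, whose shape depends only on $\epsilon$, and put $\psi=g_r*\chi$. By Duhamel's formula, the Cauchy--Schwarz inequality and (\ref{local}),
\[
\pr{u_0,\psi}=\pr{u_r,\chi}-\int_0^r\pr{\beta u_s,g_{r-s}*\chi'}ds\le C\epsilon\rho+C_\epsilon\sqrt{I\rho}\le C\epsilon\rho+C_\epsilon\rho^{3/2}.
\]
We have $\int\psi=1$, $\|\psi\|_\infty\le C$ and $\|\psi\|_2^2\le g_2(0)/\sqrt{1-\epsilon}$. Also, $\Lambda(p)\le\rho p+\rho_Bp^2e^{|p|}$. Choose $p=-\vartheta\psi$ in (\ref{ell}), with $\vartheta=\rho/(2\rho_Bg_2(0))$. Then
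\[
I\ge\vartheta\big(\rho-\pr{u_0,\psi}\big)-\rho_B\vartheta^2e^{C\vartheta}\|\psi\|_2^2\ge\frac{\rho^2}{4\rho_Bg_2(0)}\big(1-C\epsilon-C_\epsilon\sqrt\rho\big).
\]
Let $\rho\to0$, and then $\epsilon\to0$.\fin

\subsection{Point 4}

Let $\epsilon=D_B-D_A>0$, so that $\Phi(z)=D_Bz+\epsilon z^-$. We show that, for small $\epsilon$, the control (\ref{gauss}) is successful for some $c<1$. Equation (\ref{stefan}) is positively homogeneous, so that this property does not depend on $\rho$, and we may take $\rho=1$. By (\ref{stab}), success is an open condition in $c$. It is thus enough to treat $c=1$.

Let $u$ be the corresponding solution, and let $\bar u_s=1-g_{1+s}/g_2(0)$ be the solution for $\epsilon=0$. By (\ref{stab}), used with $F=-\epsilon(\bar u^-)''$, we have $\|u-\bar u\|_{L^2(\St)}\le C\epsilon$. For $\tau\in(0,1)$, Duhamel's formula reads
\[
\pr{u_1,g_\tau}=\pr{\bar u_1,g_\tau}+\epsilon\int_0^1\pr{u_s^-,g''_{1-s+\tau}}ds .
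\]
The first term is $1-g_{2+\tau}(0)/g_2(0)\le\tau$. The function $\bar u_s$ is negative exactly where
\[
x^2<2D_B(1+s)\log\frac2{1+s},
\]
and the right-hand side is at most $2D_B(1-s)$. On this set $g''_{1-s+\tau}<0$. Hence $\int_0^1\pr{\bar u_s^-,g''_{1-s+\tau}}ds\le-c_0$, for some $c_0>0$ independent of $\tau$. Finally, the norm of $g''_{1-s+\tau}$ in $L^2(\St)$ is at most $C\tau^{-3/4}$. Altogether,
\[
\pr{u_1,g_\tau}\le\tau-c_0\epsilon+C\epsilon^2\tau^{-3/4}.
\]
With $\tau=\epsilon^{6/5}$, this is negative for small $\epsilon$. Cutting off $g_\tau$ shows that the control is successful. The bound on $I$ in (\ref{gauss}), with $c<1$, now gives Point 4.\fin

\begin{thebibliography}{99}

\bibitem{BL88} M.~Bramson, J.~L.~Lebowitz. Asymptotic behavior of densities in diffusion-dominated annihilation reactions. {\it Phys. Rev. Lett.} 61 (1988), 2397--2400.

\bibitem{BL91} M.~Bramson, J.~L.~Lebowitz. Asymptotic behavior of densities for two-particle annihilating random walks. {\it J. Stat. Phys.} 62 (1991), 297--372.

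\bibitem{BB} A.~J.~Bray, R.~A.~Blythe. Exact asymptotics for one-dimensional diffusion with mobile traps. {\it Phys. Rev. Lett.} 89 (2002), 150601.

\bibitem{CRS} M.~Cabezas, L.~T.~Rolla, V.~Sidoravicius. Recurrence and density decay for diffusion-limited annihilating systems. {\it Probab. Theory Related Fields} 170 (2018), 587--615.

\bibitem{DHMP} E.~N.~Dancer, D.~Hilhorst, M.~Mimura, L.~A.~Peletier. Spatial segregation limit of a competition-diffusion system. {\it European J. Appl. Math.} 10 (1999), 97--115.

\bibitem{DG} D.~A.~Dawson, J.~G\"artner. Large deviations from the McKean--Vlasov limit for weakly interacting diffusions. {\it Stochastics} 20 (1987), 247--308.

\bibitem{DFPV} A.~De~Masi, T.~Funaki, E.~Presutti, M.~E.~Vares. Fast-reaction limit for Glauber--Kawasaki dynamics with two components. {\it ALEA} 16 (2019), 957--976.

\bibitem{DGRS} A.~Drewitz, J.~G\"artner, A.~F.~Ram\'\i rez, R.~Sun. Survival probability of a random walk among a Poisson system of moving traps. In {\it Probability in Complex Physical Systems}, Springer (2012), 119--158.

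\bibitem{KOV} C.~Kipnis, S.~Olla, S.~R.~S.~Varadhan. Hydrodynamics and large deviation for simple exclusion processes. {\it Comm. Pure Appl. Math.} 42 (1989), 115--137.

\bibitem{Li} J.-L.~Lions. {\it Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}. Dunod, Paris (1969).

\bibitem{MVK} B.~Meerson, A.~Vilenkin, P.~L.~Krapivsky. Survival of a static target in a gas of diffusing particles with exclusion. {\it Phys. Rev. E} 90 (2014), 022120.

\bibitem{MOBC} M.~Moreau, G.~Oshanin, O.~B\'enichou, M.~Coppey. Lattice theory of trapping reactions with mobile species. {\it Phys. Rev. E} 69 (2004), 046101.

\end{thebibliography}
\end{document}
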